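\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf{R}} \newcommand{\Z}{\mathbf{Z}} \newcommand{\C}{\mathbf{C}}
\newcommand{\RR}{\overline{\mathbf{R}}}
\newcommand{\Ad}{\operatorname{Ad}} \newcommand{\id}{\operatorname{id}}
\newcommand{\Sp}{\operatorname{Sp}} \newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}} \newcommand{\eps}{\epsilon}
\newcommand{\cc}{\stackrel{cc}{\sim}} \newcommand{\ac}{\stackrel{ac}{\sim}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\col}{\mathrm{col}} \newcommand{\row}{\mathrm{row}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{remark}[theo]{Remark}
\newenvironment{rem}{\begin{remark}\rm}{\end{remark}}
\newenvironment{pf}{{\it Proof.}}{\hfill$\square$\vspace{3mm}}

\title{KMS states and the flip automorphism}
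\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

A {\em flow} on a unital $C^*$-algebra $A$ is a point-norm continuous action of $\R$ by automorphisms. Flows on $A$ are said to converge if they converge at each element of $A$, uniformly for $|t|\leq1$. The limits of the flows $\Ad e^{ith}$, $h\in A_{sa}$, are called {\em approximately inner}. We write $\alpha\cc\beta$ for cocycle conjugacy. We write $\alpha\ac\beta$ ({\em almost conjugacy}) if $\sup_{|t|\leq1}\|\alpha_t-\varphi^{-1}\beta_t\varphi\|$ can be made arbitrarily small by the choice of an isomorphism $\varphi$. On UHF algebras the second relation implies the first \cite[Section 3]{K1}.

Let $\RR=[-\infty,\infty]$. We denote by $K(\alpha)$ the set of $c\in\RR$ such that $\alpha$ has a KMS state at inverse temperature $c$; at $c=\infty,-\infty,0$ this means a ground state, a ceiling state and an invariant tracial state respectively. The following facts are standard (see Sections 5.3 and 5.4 of \cite{BR}). If $\alpha^n\to\alpha$, $c_n\in K(\alpha^n)$ and $c_n\to c$, then $c\in K(\alpha)$; in particular $K(\alpha)$ is closed. It depends only on the cocycle conjugacy class of $\alpha$, and $K(\bigotimes_j\alpha^j)=\bigcap_jK(\alpha^j)$ for finite or countable tensor products. On a UHF algebra it always contains $0$.

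Let $\sigma$ be the flip $x\otimes y\mapsto y\otimes x$ of $A\otimes A$. It is {\em $\alpha$-invariantly approximately inner} if $\sigma=\lim\Ad u_n$ for unitaries $u_n$ with $\max_{|t|\leq1}\|(\alpha_t\otimes\alpha_t)(u_n)-u_n\|\to0$. A {\em UHF flow} is an infinite tensor product of flows on matrix algebras. If $A$ is a UHF algebra with $A\otimes A\cong A$, it carries a {\em universal} UHF flow $\gamma$, that is, one with $\gamma\otimes\gamma'\cc\gamma$ for all UHF flows $\gamma'$ on $A$ \cite[3.1]{K1}. The main theorem of Kishimoto's paper \cite{K1} concerns an {\em approximately inner} flow $\alpha$ with $\alpha\otimes\gamma\cc\alpha$. It says that $\alpha\cc\gamma$ exactly when the flip is $\alpha$-invariantly approximately inner.

When that theorem was proved, it was still conjectured that all flows on UHF algebras are approximately inner. Powers and Sakai \cite{PS} had shown that $K(\alpha)=\RR$ for the approximately inner ones. The conjecture was disproved by Matui and Sato \cite{MS}, and Elliott and Thomsen \cite{ET} showed that $K(\alpha)\cap\R$ can be any closed set containing $0$. Kishimoto \cite[Section 2]{K2} records the implications
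\begin{quote}
approximately inner $\Rightarrow$ MF $\Rightarrow$ KMS states at all inverse temperatures
\end{quote}
and leaves both converses open for simple algebras. (A flow is MF if it embeds in a product of flows on matrix algebras modulo null sequences.)

The condition on the flip has meanwhile become basic to Szab\'o's theory of strongly self-absorbing actions \cite{Sz1}. There are now classification theorems for Rohlin flows \cite{Sz2}, for actions on Kirchberg algebras \cite{GS}, and for strongly outer actions of discrete groups on finite algebras \cite{Ga}. Strongly self-absorbing actions of compact groups are studied in \cite{IO}. These results do not cover flows on UHF algebras, which never have the Rohlin property, and we know of no extension of Kishimoto's theorem to flows that are not approximately inner.

In this paper we remove the hypothesis of approximate innerness and classify all the flows that then appear. We will show in \ref{main} that {\em the flows $\alpha$ on $A$ with $\alpha\otimes\gamma\cc\alpha$ and with invariantly approximately inner flip are classified by $K(\alpha)$, up to cocycle conjugacy and up to almost conjugacy, and that every closed subset of $\RR$ containing $0$ occurs}. Kishimoto's theorem is the case $K(\alpha)=\RR$. If $\gamma_K$ is the flow corresponding to $K$, then an arbitrary flow $\beta$ on $A$ which absorbs $\gamma$ absorbs $\gamma_K$ if and only if $K(\beta)\subset K$.

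We will also show in \ref{PS} that both implications above can be reversed on every UHF algebra: {\em a flow on a UHF algebra is approximately inner if and only if it has a KMS state at every inverse temperature}. No assumption on the flip or on absorption is needed for this.

Both results come from an embedding theorem, \ref{emb}. In Section 2 we turn KMS states into equivariant maps to matrix algebras which are multiplicative off a very small projection. In Section 3 we turn the absence of KMS states into comparison of projections. In Section 4 we remove the small defect by solving a lifting problem. This plan is modelled on Schafhauser's proof \cite{Sc} of the quasidiagonality theorem of Tikuisis, White and Winter \cite{TWW}. The trace-kernel ideal is replaced by an ideal which sees all temperatures at once. Other borrowed ideas are credited where they are used.

\section{Matrix models}

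We fix an integer $q\geq2$ and write $\br{c}=1+|c|$. An inequality between functions of $c$ on a subset of $\RR$ is asserted only at its real points. We write $\Sp(x)$ for the Arveson spectrum, with the convention that $\alpha_t(x)=e^{ipt}x$ means $\Sp(x)\subset\{p\}$. Matrix subalgebras are always unital, and ucp stands for unital completely positive.

A {\em graded space} is a finite-dimensional Hilbert space $V$ with a self-adjoint operator $H_V$. It is {\em $n$-graded} if the eigenvalues of $H_V$ lie in $\frac1n\Z$, and {\em admissible} if $\dim V$ is a power of $q$. Direct sums and tensor products are graded in the usual way. The matrix algebra $L(V)$ carries the flow $\Ad e^{itH_V}$, and we set
$$
\chi_V(c)=\Tr(e^{-cH_V}),\qquad \omega_c(x)=\Tr(xe^{-cH_V})/\chi_V(c).
$$

\begin{prop}\label{model}
Let $\alpha$ be a flow on a UHF algebra $A$, let $F$ be a finite subset of the unit ball of $A$, and let $n\geq1$. There are an admissible $n$-graded space $W$, a ucp map $\psi:A\to L(W)$, an invariant projection $d\in L(W)$ and an open set $O\supset K(\alpha)$ such that
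\begin{enumerate}
\item $\|\Ad e^{itH_W}\psi(a)-\psi\alpha_t(a)\|\leq5/n$ for $a\in F$ and $|t|\leq1$;
\item $\|(1-d)g(1-d)\|\leq1/n$, where $g=\sum_{a\in F}(\psi(a^*a)-\psi(a)^*\psi(a))$;
\item $\omega_c(d)\leq2e^{-n\br{c}}$ on $O$.
\end{enumerate}
\end{prop}
\begin{pf}
We first fix $c_0\in K(\alpha)$ and construct $(W,\psi,d)$, with $W$ $n$-graded but perhaps not admissible, which satisfies (1), (2) and $\omega_c(d)<e^{-n\br{c}}$ near $c_0$.

{\em The case $c_0=\infty$.} (The case $c_0=-\infty$ is symmetric.) We use a slowly varying cut-off, as in \cite{Vo}. Let $(\pi,\Omega)$ be the GNS representation of a ground state, and let $H\geq0$ implement $\alpha$ with $H\Omega=0$. Put $H'=\lfloor nH\rfloor/n$ and $m=2n^2$. Choose finite-rank projections $R_0\leq\dots\leq R_m$ commuting with $H'$ such that $R_0$ has range $\C\Omega$ and
$$
\|(1-R_{j+1})\pi\alpha_t(a)R_j\|<\eta\qquad(a\in F\cup F^*,\ |t|\leq1).
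$$
Let $W$ be the range of $R_m$, and set
$$
\psi=R_m\pi(\cdot)R_m,\quad G=\sum_{j<m}(R_m-R_j),\quad H_W=H'R_m+G/n,\quad d=R_m-R_{m-1}.
$$
If $\eta$ is small, then (2) holds and $\psi\alpha_t(a)$ is so nearly block tridiagonal that $\|[G,\psi\alpha_t(a)]\|\leq3$. Since $G$ commutes with $H'$ and $\|H-H'\|\leq1/n$, we get (1). As $H_W\Omega=0$ and $H_Wd\geq2nd$, we have $\omega_c(d)\leq(\dim W)e^{-2nc}$ for $c>0$, which suffices.

{\em The case $c_0\in\R$.} Let $\omega$ be a KMS state at $c_0$. The von Neumann algebra $N=\pi_\omega(A)''\rtimes_\alpha\R$ is injective. We regard $A\subset N$ and denote the canonical unitaries by $e^{itH}$. The dual weight $\hat\omega$ has modular group $\Ad e^{-ic_0tH}$, and $\hat\omega(f(H))$ is a fixed multiple of $\int f(s)\,ds$ for $f\geq0$ \cite[X.1]{Ta}. Let $P=1_{[0,L]}(H)$ and let $\varphi$ be the normalized restriction of $\hat\omega$ to $PNP$. Then $\varphi$ is proportional to $\tau(e^{-c_0H}\,\cdot\,)$ for a normal tracial state $\tau$ of $PNP$.

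If $\Sp(a)\subset(-r,r)$, then $(1-P)a1_{[r,L-r]}(H)=0$, and so $\varphi(Pa^*(1-P)aP)\leq2r\|a\|^2/L$. By density $\varphi(Pa^*(1-P)aP)\to0$ as $L\to\infty$ for all $a\in A$. Put $H'=P\lfloor nH\rfloor/n$ and let $\varphi'$ be the state proportional to $\tau(e^{-c_0H'}\,\cdot\,)$. Since $\varphi'\leq e^{2|c_0|}\varphi$, the same convergence holds for $\varphi'$.

Fix $L$. As $PNP$ is injective, $\tau$ is amenable. Hence there is a net of ucp maps into matrix algebras which are asymptotically multiplicative in the normalized Hilbert--Schmidt norm and asymptotically trace preserving \cite[6.2.7]{BO}. Write them in Stinespring form $R\pi(\cdot)R$, with $R$ of finite rank. Along the net
$$
\|[R,\pi(x)]\|_{HS}/\|R\|_{HS}\to0,\qquad \Tr(R\pi(x))/\Tr R\to\tau(x).
$$
Let $e_i$ be the finitely many eigenprojections of $H'$. Replace $R$ by the spectral projection of $\sum_i\pi(e_i)R\pi(e_i)$ for $(1/2,1]$. This changes $R$ by $o(\|R\|_{HS})$ in Hilbert--Schmidt norm, so we may assume that $R$ commutes with $\pi(H')$. Let $W$ be the range of $R$, $H_W=R\pi(H')$, and $\psi(a)=R\pi(PaP)R$. Then
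\begin{equation}\label{cov}
\|\Ad e^{itH_W}\psi(a)-\psi\alpha_t(a)\|\leq2|t|\,\|a\|/n\qquad(a\in A,\ t\in\R),
\end{equation}
and $\omega_{c_0}(g)$ converges along the net to $\sum_{a\in F}\varphi'(Pa^*(1-P)aP)$. Thus (1) holds and $\omega_{c_0}(g)$ can be made arbitrarily small.

By (\ref{cov}) there is an $s\in(0,1]$, depending only on $\alpha$, $F$ and $n$, such that $\|\Ad e^{itH_W}(g)-g\|\leq1/2n$ for $0\leq t\leq s$. Let $\bar g$ be the mean of $\Ad e^{itH_W}(g)$ over the period $[0,2\pi n]$. Then $g\leq 1/2n+(2\pi n/s)\bar g$. The spectral projection $d$ of $\bar g$ for $(s/4\pi n^2,\infty)$ therefore satisfies (2), and $\omega_{c_0}(d)\leq4\pi n^2s^{-1}\omega_{c_0}(g)$. So we can arrange $\omega_c(d)<e^{-n\br{c}}$ at $c_0$, and hence near $c_0$.

{\em Gluing.} By compactness we obtain triples $(W_j,\psi_j,d_j)$, $1\leq j\leq r$, satisfying the required estimate on open sets $O_j$ which cover $K(\alpha)$. Add the triple $W_0=\C$, $\psi_0=$ the trace of $A$, $d_0=1$, with $O_0=\emptyset$. Apply the following lemma with $w_j=\dim W_j$, and set
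$$
W=\bigoplus_jW_j\otimes Z_j,\qquad\psi=\bigoplus_j\psi_j\otimes1,\qquad d=\bigoplus_jd_j\otimes1.
$$
Then (1) and (2) persist. There is a constant $b$ with $e^{-b\br{c}}\leq\chi_{W_j}(c)\leq e^{b\br{c}}$ for all $j$ and $c$. At $c\in O$, the summands with $c\in O_j$ together contribute at most $e^{-n\br{c}}$ to $\omega_c(d)$. Each of the others contributes at most $e^{(2b-\kappa)\br{c}}$. A large $\kappa$ gives (3).
\end{pf}

\begin{lem}\label{weights}
Let $K\subset\RR$ be a non-empty closed set covered by open sets $O_1,\dots,O_r$, put $O_0=\emptyset$, and let $w_0=1,w_1,\dots,w_r$ be positive integers. There is an open set $O\supset K$ with the following property. For each $\kappa>0$ there are $1$-graded spaces $Z_0,\dots,Z_r$, some possibly zero, such that $\sum_jw_j\dim Z_j$ is a power of $q$ and
$$
\chi_{Z_j}(c)\leq e^{-\kappa\br{c}}\sum_i\chi_{Z_i}(c)\quad\mbox{on }O\setminus O_j\qquad(0\leq j\leq r).
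$$
\end{lem}
\begin{pf}
Choose $-\infty=c_0<c_1<\dots<c_{m+1}=\infty$ so that each interval $I_k=[c_k,c_{k+1}]$ which meets $K$ lies in some $O_{j(k)}$. Let $O$ be the complement of the union of the other intervals. Put $\ell_k(c)=b+\sum_{i=1}^k(c-c_i)$, with $b$ so large that all $\ell_k(0)\geq0$, and put $\ell=\max_k\ell_k$. Then $\ell=\ell_k$ on $I_k$. For some $\eta>0$ we have $\ell(c)-\ell_k(c)\geq\dist(c,I_k)\geq\eta\br{c}$ outside $O_{j(k)}$.

For a large integer $N\geq\kappa$ and each $I_k$ meeting $K$, let $V_k$ have dimension $\lceil e^{N\ell_k(0)}\rceil$ and $H_{V_k}=-Nk$. Then $e^{N\ell_k}\leq\chi_{V_k}\leq2e^{N\ell_k}$. Hence $Z_j=\bigoplus_{j(k)=j}V_k$ satisfies the inequality for $j\geq1$.

To correct the dimension, put $D=2\sum_{j\geq1}w_j\dim Z_j$ and write a large power of $q$ as $LD+D'$ with $0\leq D'<D$. Let $Z_0=\C^{D'}$, where $H_{Z_0}$ is a scalar that is an eigenvalue of some $H_{Z_j}$. Then tensor each $Z_j$, $j\geq1$, with a space having the eigenvalues $\pm N$, each with multiplicity $L$. The inequalities for $j\geq1$ persist, and $\chi_{Z_0}(c)\leq(D/L)e^{-N|c|}\sum_i\chi_{Z_i}(c)$. This suffices when $L$ is large.
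\end{pf}

\section{Comparison}

In this section $\rho$ is a flow on a UHF algebra $C$. For a family $x=(x_i)$ we write $\|x\|_{\col}=\|\sum x_i^*x_i\|^{1/2}$ and $\|x\|_{\row}=\|\sum x_ix_i^*\|^{1/2}$.

For the trivial flow the next proposition is close to known results on catalytic stochastic dominance, where the parameter space $\RR$ also appears \cite{Fr,MPST}. The use of random matrices for comparison is due to Haagerup and Thorbj{\o}rnsen \cite{HT1}.

\begin{prop}\label{comp}
For each $\eps\in(0,1)$ the following holds for all sufficiently large $n$. Let $F$ be a finite subset of the unit ball of $C$. Let $X$ and $Y\neq0$ be $n$-graded spaces with $\chi_X\leq\chi_Y/n$ on a neighbourhood of $K(\rho)$. Then there are an admissible $n$-graded space $Z$ and $v\in C\otimes L(X\otimes Z,Y\otimes Z)$ such that
$$
\Sp(v)\subset[-\eps,\eps],\qquad\|v^*v-1\|<2\eps,\qquad\|[v,b\otimes1]\|<2\eps\quad(b\in F).
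$$
\end{prop}
\begin{pf}
Every point of $\RR$ has a neighbourhood on which
$$
\chi_X(c)\sum_ie^{cp_i}x_ix_i^*\leq\chi_Y(c)/n
$$
for some finite family $(x_i,p_i)$ satisfying (1) and (2) of \ref{para} below. For points of $K(\rho)$ take the single pair $(1,0)$, and for other points use that lemma. Choose finitely many such neighbourhoods $O_1,\dots,O_r$ covering $\RR$, with families $(x_{ji},p_{ji})_i$ in which all $x_{ji}\neq0$. For $j=0$ use the single pair $(1,0)$. Apply \ref{weights} with $K=\RR$, $w_j=1$ and a large $\kappa$. With $Z=\bigoplus_jZ_j$ we get
$$
\Sigma(c):=\sum_{j,i}\chi_X(c)\chi_{Z_j}(c)e^{cp_{ji}}x_{ji}x_{ji}^*\leq\frac2n\chi_Y(c)\chi_Z(c)\qquad(c\in\R).
$$

Both sides are Laurent polynomials with positive coefficients in $y=(q-1)e^{-c/n}$. Hence $\frac3n\chi_Y\chi_Z-\Sigma$ is a power of $y$ times a polynomial $P(y)=\sum_{k=0}^DP_ky^k$, $P_k\in C_{sa}$, such that $P(y)\geq\eta(1+y)^D$ for $y>0$ and some $\eta>0$. P\'olya's argument shows that $(1+y)^NP(y)$ has positive coefficients for large $N$. Indeed, with $s=l/(N+D)$,
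$$
\binom{N}{l-k}\Big/\binom{N+D}{l}-s^k(1-s)^{D-k}\to0
$$
uniformly in $0\leq l\leq N+D$, while $\sum_kP_ks^k(1-s)^{D-k}\geq\eta$. Now $1+y=\chi_V$ for an $n$-graded space $V$ of dimension $q$. Replace each $Z_j$ by $Z_j\otimes V^{\otimes N}$. Denoting eigenspaces by subscripts, we then have
\begin{equation}\label{coef}
\sum_{j,i}\dim(X\otimes Z_j)_{\lambda+p_{ji}}\,x_{ji}x_{ji}^*\leq\frac3n\dim(Y\otimes Z)_\lambda\qquad(\lambda\in\R).
\end{equation}

Let $(s_\nu)$ be the family of all the elements
$$
(\dim(Y\otimes Z)_\lambda)^{-1/2}\,x_{ji}\otimes e_{\xi'\xi}.
$$
Here $\xi$ and $\xi'$ run over orthonormal bases of $(X\otimes Z_j)_{\lambda+p_{ji}}$ and $(Y\otimes Z)_\lambda$, and $e_{\xi'\xi}$ is the matrix unit taking $\xi$ to $\xi'$. By (\ref{coef}) the second space is non-zero whenever the first is. Hence $\sum s_\nu^*s_\nu=\sum_{j,i}x_{ji}^*x_{ji}\otimes1_{X\otimes Z_j}$, which is within $\eps$ of $1$. In the same way $\|([s_\nu,b])\|_{\col}<\eps$ for $b\in F$. Also $\Sp(s_\nu)\subset[-\eps,\eps]$, and $\|(s_\nu)\|_{\row}^2\leq3/n$ by (\ref{coef}).

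Let $l_\nu,l'_\nu$ be the creation operators of distinct orthonormal vectors on a full Fock space, so that $(l_\nu+l_\nu'^*)$ is a circular family. Put $S=S_1+S_2$, where $S_1=\sum s_\nu\otimes l_\nu$ and $S_2=\sum s_\nu\otimes l_\nu'^*$. Then $\|S_1^*S_1-1\|<\eps$, $\|[S_1,b]\|<\eps$ and $\|S_2\|^2\leq3/n$. So $\|S^*S-1\|<2\eps$ and $\|[S,b]\|<2\eps$ once $n$ is large in terms of $\eps$.

By \cite{HT2} there are matrices $G^k_\nu\in M_k$ such that the norm of each $*$-polynomial in $(G_\nu^k)_\nu$ converges, as $k\to\infty$, to its norm in the circular family. Since $C$ is nuclear, the last two inequalities hold for $v=\sum s_\nu\otimes G^k_\nu$ when $k$ is large. Take for $k$ a power of $q$, and replace $Z$ by $Z\otimes\C^k$ with $H_{\C^k}=0$.
\end{pf}

The first step in the proof of the lemma is a KMS version of a familiar characterization of traceless algebras (cf.\ \cite{Ha}).

\begin{lem}\label{para}
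For each $\eps\in(0,1)$ the following holds for all sufficiently large $n$. Given $c_0\in\RR\setminus K(\rho)$, $\kappa>0$ and a finite subset $F$ of the unit ball of $C$, there are finitely many $x_i\in C$ and $p_i\in\frac1n\Z$ such that
\begin{enumerate}
\item $\Sp(x_i)\subset[p_i-\eps,p_i+\eps]$;
\item $\|\sum x_i^*x_i-1\|<\eps$, and $\|([x_i,b])\|_{\col}<\eps$ for $b\in F$;
\item $\|(e^{cp_i/2}x_i)\|_{\row}\leq e^{-\kappa\br{c}}$ near $c_0$.
\end{enumerate}
\end{lem}
\begin{pf}
Let $\eta=\eps/100$. Fix a Schwartz function $f$ with $\int|f|^2=1$ whose Fourier transform is supported in $[-\eps,\eps]$. Put $T=2\pi n$ and $I=[-T/2,T/2]$. Our only requirement on $n$ is
\begin{equation}\label{tail}
\sum_{m\neq0}\|f\|_{L^2(I+mT)}<\eta.
\end{equation}
For a finite family $y$ of elements with compact spectra, put $r_y(c)=\|\rho_{-ic/2}(y)\|_{\row}$.

{\em Step 1. For each $\kappa'>0$ there is such a family with $\|\sum y_i^*y_i-1\|<\eta$ and $r_y(c)\leq e^{-\kappa'\br{c}}$ near $c_0$.}

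Suppose that $c_0\in\R$ and write $y^\sharp=\rho_{-ic_0/2}(y)$. The finite sums of elements $y^*y-y^\sharp y^{\sharp*}$ form a real vector space, because replacing $y$ by $y^{\sharp*}$ changes the sign. By polarization, a state vanishing on this space is a KMS state at $c_0$ (note that $c_0\neq0$). So by the Hahn--Banach theorem the space contains an element $\geq1$. This gives a family $y$ and constants $\Lambda$ and $\lambda=1-\Lambda^{-1}$ with
$$
1\leq h:=\sum y_i^*y_i\leq\Lambda,\qquad\sum y_i^\sharp y_i^{\sharp*}\leq\lambda h.
$$
These inequalities survive if $y$ is replaced by $(l^{-1/2}\rho_{t_j}(y_i))_{i,\,j\leq l}$. Using Riemann sums over long intervals, we can thus make $h$ as nearly invariant as we wish on compact sets of times.

Fix a Schwartz function $f_0$ with integral $1$ and compactly supported Fourier transform, and put $g=\int f_0(t)\rho_t(h^{-1/2})\,dt$. The element $g^\sharp$ is given by the same formula with $f_0(t+ic_0/2)$, which is integrable with integral $1$. So both $g$ and $g^\sharp$ can be made arbitrarily close to $h^{-1/2}$. Then $a_i=y_ig$ satisfies
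$$
\sum a_i^\sharp ha_i^{\sharp*}\leq\tfrac{1+\lambda}2\,h,
$$
with $\sum a_i^*a_i$ arbitrarily close to $1$. The family of all products of $m$ of the $a_i$ has $r(c_0)^2\leq\Lambda(\frac{1+\lambda}2)^m$. Choose first $m$ and then the averaging. The claim follows by the continuity of $r$.

Suppose that $c_0=\infty$; the case $-\infty$ is symmetric. A state is a ground state if it vanishes on $y^*y$ for all $y$ with compact spectrum in $(-\infty,0)$ \cite[5.3.19]{BR}. By the compactness of the state space there are $\mu>0$ and a family $y$ with spectra in $(-\infty,-2\mu]$ such that $h=\sum y_i^*y_i\geq1$. Proceed as before, with the Fourier transform of $f_0$ supported in $[-\mu,\mu]$. The $m$-fold products have spectra in $(-\infty,-m\mu]$. So $r(c)=O(e^{-m\mu c/2})$ as $c\to\infty$, and it suffices to take $m\mu>2\kappa'$.

{\em Step 2.} Choose a matrix subalgebra $M_k\subset C$, with matrix units $e_{uv}$, which contains $\rho_t(F)$, $t\in I$, to within $\eta$. Set
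$$
z_{iuv}=k^{-1/2}\sum_we_{wu}y_ie_{vw}\in C\cap M_k'.
$$
Then $\sum z_{iuv}^*z_{iuv}$ is the conditional expectation of $\sum y_i^*y_i$ onto $C\cap M_k'$. In this formula replace the $e_{uv}$ by nearby elements with compact spectra. As $\|y\|_{\col}\leq2$, these can be chosen independently of $y$ so that
$$
\Big\|\sum z_{iuv}^*z_{iuv}-1\Big\|<2\eta,\qquad\|[\rho_t(z),b]\|_{\col}<6\eta\quad(t\in I,\ b\in F).
$$
Moreover $r_z(c)\leq e^{b_1\br{c}}r_y(c)$ with $b_1$ independent of $y$. We relabel this family as $(z_i)$.

{\em Step 3.} For $p\in\frac1n\Z$ put
$$
x_{ip}=T^{-1/2}\int e^{-ipt}f(t)\rho_t(z_i)\,dt.
$$
Only finitely many of these are non-zero, and $\Sp(x_{ip})\subset[p-\eps,p+\eps]$. Split the integral over the intervals $I+mT$ and use Parseval's identity on each. For the part over $I$, the sum of the $x_{ip}^*x_{ip}$ is $\int_I|f(t)|^2\rho_t(\sum z_i^*z_i)\,dt$, which is within $3\eta$ of $1$. By (\ref{tail}) the remaining parts have total column norm at most $2\eta$. The same splitting gives $\|([x_{ip},b])\|_{\col}\leq6\eta+4\eta$. This proves (2).

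A shift of contour gives
$$
e^{cp/2}x_{ip}=T^{-1/2}\int e^{-ipt}f(t-ic/2)\,\rho_t\rho_{-ic/2}(z_i)\,dt.
$$
By the Paley--Wiener estimate, $|f(t-ic/2)|$ is at most a constant times $e^{|c|}(1+t^2)^{-1}$. Parseval's identity for rows now yields $\|(e^{cp/2}x_{ip})\|_{\row}\leq e^{b_2\br{c}}r_z(c)$, with $b_2$ independent of $z$. Taking $\kappa'=\kappa+b_1+b_2$ gives (3).
\end{pf}

\section{Lifting}

We fix a flow $\rho$ on a UHF algebra $C$, an invariant unital $C^*$-subalgebra $B\subset C$, and open sets $O_n\supset K(\rho)$, $n\geq1$.

Let $(U_n,\gamma^n)$ be the tensor product of the flows on $L(V)$, where $V$ runs over the admissible $n$-graded spaces, each isomorphism class being repeated infinitely often. Thus $U_n\cong M_{q^\infty}$. Elements of finite subproducts are called {\em local}. The product states $\omega_c$ are tracial on the fixed point algebra of $U_n$.

Let $E$ be the $C^*$-algebra of bounded sequences $x_n\in C\otimes U_n$ for which the functions $t\mapsto(\rho_t\otimes\gamma^n_t)(x_n)$ are equicontinuous, modulo null sequences. It carries a flow $\theta$ and contains $C$. Let $E_0$ be the subalgebra given by sequences $x_n\in U_n$. By equicontinuity, a strict norm estimate in $E$ which holds for $|t|\leq1$ holds for the $n$-th terms, uniformly in $|t|\leq1$, when $n$ is large.

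A projection $d\in E_0$ is {\em negligible} if it is represented by local invariant projections $d_n$ such that
\begin{equation}\label{negl}
\omega_c(d_n)\leq(ne^{|c|})^{-m_n}\quad\mbox{on }O_n
\end{equation}
for some non-negative integers $m_n\to\infty$. We define
$$
J=\bigcup_{d\ \mathrm{negligible}}d(E\cap B')d,\qquad M=\{x\in E\cap B'\mid xJ\cup Jx\subset J\}.
$$

\begin{lem}\label{ideal}
\begin{enumerate}
\item $M$ is an invariant $C^*$-algebra containing $E_0$ and $C\cap B'$, and $J$ is an invariant closed ideal of $M$. Each separable subset of $J$ lies in $dJd$ for a negligible $d$.
\item Let $S\subset M$ be separable, $d$ negligible, and $p_1,\dots,p_r\in\R$. There are $v_1,\dots,v_r\in J$ such that, for $x\in S\cup\{1\}$,
$$
\theta_t(v_j)=e^{ip_jt}v_j,\quad v_j^*v_j=d,\quad dv_j=0,\quad v_i^*xv_j=\delta_{ij}v_1^*xv_1.
$$
\end{enumerate}
\end{lem}
\begin{pf}
(1) If $d^1,d^2,\dots$ are negligible, so is $(\bigvee_{j\leq j(n)}d^j_n)_n$ when $j(n)\to\infty$ slowly. Hence $J$ is a $C^*$-algebra with the stated local units, and it is an ideal of $M$. Clearly $C\cap B'\subset M$.

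A dense set of elements $x\in E_0$ is represented by local elements $x_n$ with spectra in a fixed interval $[-R,R]$. Such an $x_n$ is a sum of at most $2Rn+1$ eigenoperators $x_{np}$. The range projection of $x_{np}d_n$ is invariant, and by the KMS condition its value under $\omega_c$ is at most $e^{R|c|}\omega_c(d_n)$. The suprema over $p$ of these projections therefore define a negligible $d'$, and $xd=d'xd\in J$. Thus $E_0\subset M$.

(2) We may represent $d$ and a countable dense subset of $S$ so that, for each $n$, all the $n$-th terms involve only one finite subproduct of $U_n$. Choose a further tensor factor of $U_n$, of size independent of $n$, containing matrix units $f^n_{ij}$, $0\leq i,j\leq r$, such that $f^n_{j0}$ is an eigenoperator with eigenvalue within $1/n$ of $p_j$. They define $f_{ij}\in E_0$ commuting with $S$ and $d$. There is a constant $R$ with $\omega_c(f^n_{00})\geq e^{-R\br{c}}$ for all $n$ and $c$.

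Let $l=\lfloor m_n/2\rfloor$, with $m_n$ as in (\ref{negl}). Choose another factor $L(V)$, where $H_V$ has the eigenvalues $0,l,-l$ with multiplicities $1,n^l,b$, and $b\geq n^l$ is the least integer making $V$ admissible. The projection $g_n$ onto the first eigenvector satisfies
$$
(3q)^{-1}(ne^{|c|})^{-l}\leq\omega_c(g_n)\leq(ne^{|c|})^{-l}.
$$
Hence $e_n=(1-d_n)f^n_{00}g_n$ defines a negligible projection $e$, and $\omega_c(d_n)\leq\omega_c(e_n)/n$ on $O_n$ for large $n$.

Apply \ref{comp} to the ranges of $d_n$ and $e_n$ in a finite subproduct, realizing $L(Z)$ as yet another factor of $U_n$. Let the tolerance tend slowly to $0$, and let the finite sets increase to a dense subset of the unit ball of $C$. We obtain an invariant $v\in E\cap C'$ with $v^*v=d$ and $v=evd$. So $v\in J$, and $v_j=f_{j0}v$ has the required properties.
\end{pf}

We will use a {\em diagonal argument} twice. Suppose that a bounded sequence of elements $x^k\in J$ satisfies countably many polynomial relations, with coefficients in $M$, and an equivariance relation for $|t|\leq1$, with errors tending to $0$. Choose one negligible $d$ with $x^k=dx^kd$ for all $k$. If $k(n)\to\infty$ slowly, then $(d_nx_n^{k(n)}d_n)_n$ commutes asymptotically with $B$ and satisfies the relations exactly modulo null sequences. It is equicontinuous by the equivariance relation, so it is an exact solution in $J$. The same applies to uniformly bounded linear maps from a separable $C^*$-algebra into $J$.

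For the rest of this section $\alpha$ is a flow on a UHF algebra $A$. A {\em $J$-morphism} is an equivariant ucp map $\psi:A\to M$ which is multiplicative modulo $J$. The next two lemmas are local equivariant forms of the absorption theorems of Voiculescu and Kasparov.

\begin{lem}\label{glimm}
Let $\psi$ be a $J$-morphism, $\mu:A\to J$ an equivariant completely positive map, $d_0$ a negligible projection and $p\in\R$. There is a $w\in J$ with $d_0w=0$, $\theta_t(w)=e^{ipt}w$ and $w^*\psi(a)w=\mu(a)$ for all $a\in A$.
\end{lem}
\begin{pf}
We may assume that $\|\mu\|\leq1$. Fix $\eps\in(0,1)$, $T>\eps^{-2}$, and a finite subset $F\ni1$ of the unit ball of $A$. Choose a matrix subalgebra $A_0$, with matrix units $e_{ij}$, which contains $\alpha_{-t}(F)$, $0\leq t\leq T$, to within $\eps$. The matrix $(\mu(e_{ij}))$ is positive, so $\mu(e_{ij})=\sum_mb_{mi}^*b_{mj}$ with $b_{mi}\in J$. Let $d$ be a negligible projection which is a unit for the $b_{mi}$, for $d_0\psi(A)$, and for all $\psi(a)\psi(a')-\psi(aa')$.

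For $v\in J$ with $v^*v=d$ and $dv=0$, put $(a\otimes b)\cdot v=\psi(a)vb$. This extends contractively to the projective tensor product $A\hat\otimes J$. Note that $\psi(a)\psi(a')v=\psi(aa')v$ and $d_0\psi(a)v=0$. Define $T$-periodic functions by
$$
\zeta_{lm}(t)=\sum_i\alpha_t(e_{il})\otimes\theta_t(b_{mi})\qquad(0\leq t<T).
$$
Evaluating at $a=\alpha_t(e_{ij})$, we see that for every such $v$
\begin{equation}\label{rec}
\sum_{l,m}(\zeta_{lm}(t)\cdot v)^*\psi(a)(\zeta_{lm}(t)\cdot v)=\mu(a)\qquad(a\in\alpha_t(A_0)).
\end{equation}
Both sides are completely positive contractions on $A$, so they agree on $F$ to within $2\eps$.

Choose trigonometric polynomials $\zeta'_{lm}(t)=\sum_ke^{2\pi ikt/T}\zeta_{lmk}$ with values in $A\hat\otimes J$ such that $T^{-1}\int_0^T\sum_{l,m}\|\zeta_{lm}-\zeta'_{lm}\|^2\,dt<\eps^2$. Apply \ref{ideal}(2) with $S=\psi(A)$ to get elements $v_{lmk}$ with eigenvalues $p-2\pi k/T$, and let $v$ be one of them. Put $w=\sum\zeta_{lmk}\cdot v_{lmk}$. Then $d_0w=0$, and Parseval's identity gives
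\begin{equation}\label{pars}
w^*\psi(a)w=\frac1T\int_0^T\sum_{l,m}(\zeta'_{lm}(t)\cdot v)^*\psi(a)(\zeta'_{lm}(t)\cdot v)\,dt.
\end{equation}
Hence $\|w^*\psi(a)w-\mu(a)\|\leq5\eps$ for $a\in F$.

The element $e^{-ips}\theta_s(w)$ is obtained in the same way from the function $t\mapsto(\alpha_s\otimes\theta_s)\zeta'(t-s)$. Now $(\alpha_s\otimes\theta_s)\zeta(t-s)=\zeta(t)$ outside an arc of length $|s|$. On that arc both sides, applied to $v$, have column norm at most $1$, by the computation of (\ref{rec}) with $a=1$. So (\ref{pars}), applied to the difference with $a=1$, gives
$$
\|e^{-ips}\theta_s(w)-w\|\leq2\eps+2(|s|/T)^{1/2}\leq4\eps\qquad(|s|\leq1).
$$
The diagonal argument completes the proof.
\end{pf}

A {\em covariant module} is a Hilbert $M$-module $X$ with a continuous action of $\R$ compatible with $\theta$ and a unital covariant representation $\pi$ of $A$. The actions on $X$ and on its adjointable operators are also denoted by $\theta$. We call $X$ {\em elementary} if it is a countable orthogonal sum of submodules $\overline{\mathrm{span}}\,\pi(A)\xi_jM$ with $\theta_t(\xi_j)=e^{ip_jt}\xi_j$. Let $I(X)$ be the closed span of the operators $\xi\br{\xi',\cdot\,}$ with $\xi,\xi'\in XJ$. It is an ideal in the algebra of adjointable operators. We identify $J$ with the upper left corner of $I(M\oplus X)$.

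\begin{lem}\label{trans}
Let $\psi$ be a $J$-morphism, $(X,\pi)$ an elementary covariant module, $\Psi=\psi\oplus\pi$, and $S$ a separable subset of $I(M\oplus X)$. There are an invariant $C^*$-subalgebra $I_0$ of $I(M\oplus X)$, with $S\subset I_0$ and $\Psi(A)I_0\subset I_0$, and an equivariant homomorphism $\Theta:I_0\to J$ such that
$$
\Theta(\Psi(a)k)=\psi(a)\Theta(k)\quad(a\in A,\ k\in I_0),\qquad\Theta(k)=k\quad(k\in S\cap J).
$$
\end{lem}
\begin{pf}
Let $D=C^*(\psi(A))$. For a negligible $d$ put
$$
Y=\overline{\mathrm{span}}\,DdM\oplus\bigoplus_j\overline{\mathrm{span}}\,\pi(A)\xi_jdM.
$$
This submodule is invariant under $\theta$ and $\Psi(A)$. Let $I_0$ be the closed span of the operators $\xi\br{\xi',\cdot\,}$ with $\xi,\xi'\in Y$. By \ref{ideal}(1) we can choose $d$ so that $S\subset I_0$ and $d$ is a unit for $S\cap J$ and for all $\psi(a)\psi(a')-\psi(aa')$.

By \ref{glimm} choose $w_1,w_2,\ldots\in J$ inductively so that
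$$
\theta_t(w_j)=e^{ip_jt}w_j,\qquad w_j^*\psi(a)w_j=d\br{\xi_j,\pi(a)\xi_j}d,\qquad d_jw_j=0,
$$
where $d_j$ is a negligible unit for $Dd,Dw_1,\dots,Dw_{j-1}$. Define $V:Y\to J$ to be the identity on the first summand and $V(\pi(a)\xi_jdx)=\psi(a)w_jx$ on the others. By the choice of the $w_j$, it is an equivariant module map which preserves inner products, and $V\Psi(a)=\psi(a)V$. The homomorphism given by $\Theta(\xi\br{\xi',\cdot\,})=(V\xi)(V\xi')^*$ is as required.
\end{pf}

The next construction makes projections almost invariant. It is a concrete substitute for Connes' Thom isomorphism \cite{Co}. Its point is that the estimates do not depend on how fast the projection moves under the flow.

For a covariant module $(X,\pi)$ and $T>0$, let $\tilde X=L^2(\R/T\Z)\otimes X$. We give it the action $(\theta_s\xi)(t)=\theta_s(\xi(t-s))$ and the representation $\tilde\pi=1\otimes\pi$. It is the sum of the invariant submodules $X^{(j)}=e^{2\pi ijt/T}\otimes X$. Let $\Pi$ be the projection onto $X^+=\bigoplus_{j\geq1}X^{(j)}$. If $X$ is elementary, so is $X^+$. For a projection $Q$ on $X$ with norm continuous orbit, define a multiplication operator $w_Q$ and a projection $R(Q)$ by
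$$
w_Q(t)=1+(e^{2\pi it/T}-1)\theta_t(Q)\quad(0\leq t\leq T),\qquad R(Q)=w_Q^*\Pi w_Q.
$$
Note that $w_Q$ is a continuous loop of unitaries.

\begin{lem}\label{toep}
\begin{enumerate}
\item $\|R(Q)-R(Q')\|\leq4\|Q-Q'\|$.
\item $\|[R(Q),\tilde\pi(a)]\|\leq4\max_{0\leq t\leq T}\|[Q,\pi\alpha_{-t}(a)]\|$.
\item $\|\theta_s(R(Q))-R(Q)\|\leq4\pi|s|/T$.
\item If $P$ is an invariant projection, then $R(P)$ is the projection onto $PX^{(0)}\oplus X^+$. If moreover $Q-P\in I(X)$, then $R(Q)-R(P)\in I(\tilde X)$.
\end{enumerate}
\end{lem}
\begin{pf}
The projection $\Pi$ is invariant and commutes with $\tilde\pi(A)$, so (1) and (2) are immediate. For (3) let $0<s<T$. If $t\geq s$, then $\theta_s(w_Q(t-s))-w_Q(t)$ is $\theta_t(Q)$ times a scalar of modulus at most $2\pi s/T$. If $t<s$, the two terms are within $2\pi(s-t)/T$ and $2\pi t/T$ of $1$. So $\|\theta_s(w_Q)-w_Q\|\leq2\pi s/T$.

The first part of (4) holds because $w_P(t)=e^{2\pi it/T}P+1-P$. For the second write
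$$
R(Q)-R(P)=(w_Q-w_P)^*[\Pi,w_P]+w_Q^*[\Pi,w_Q-w_P],
$$
and approximate $w_Q-w_P$ uniformly by trigonometric polynomials with coefficients in $I(X)$. The commutator of $\Pi$ with a trigonometric polynomial has only finitely many non-zero matrix entries. Hence both terms lie in $I(\tilde X)$.
\end{pf}

Let $(R_r)_{0\leq r\leq1}$ be a path of projections with Lipschitz constant at most $8\pi$. Its {\em transport} is the unitary $v=u_{100}\cdots u_1$, where $u_j$ is the unitary part of the invertible element
$$
R_{j/100}R_{(j-1)/100}+(1-R_{j/100})(1-R_{(j-1)/100}).
$$
It satisfies $vR_0v^*=R_1$. It is a limit of non-commutative polynomials in the $R_{j/100}$, and both the polynomials and the rate of convergence are independent of the path. So transport is compatible with quotient maps. For the same reason, if all the $R_r$ are almost invariant, or almost commute with a given contraction, then the same holds for $v$, with universal estimates.

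\begin{prop}\label{exist}
Let $\iota$ be a unital embedding of $A$ into the fixed point algebra of $M$, and let $\psi$ be a $J$-morphism whose range commutes with $\iota(A)$. There is a unital equivariant homomorphism $\phi:A\to M$ with $\phi(a)-\psi(a)\in J$ for all $a\in A$.
\end{prop}
\begin{pf}
Let $X=A\otimes_\psi M$ be the Stinespring module, with its natural action and representation $\pi$. It is generated by the invariant vector $\xi=1\otimes1$. The projection $P=\xi\br{\xi,\cdot\,}$ is invariant, $PX\cong M$, and $P\pi(\cdot)P=\psi$. The vector $\pi(a)\xi-\xi\psi(a)$ has inner square $\psi(a^*a)-\psi(a)^*\psi(a)\in J$, so $P$ commutes with $\pi(A)$ modulo $I(X)$. The formula $\iota'(b)(a\otimes x)=a\otimes\iota(b)x$ defines a representation $\iota'$ of $A$ by invariant operators commuting with $\pi(A)$ and with $P$.

Fix $\eps>0$ and a finite subset $F$ of the unit ball of $A$. Take $T$ large, and then a matrix subalgebra $A_0$ which almost contains $\alpha_{-t}(F)$ for $0\leq t\leq T$. If $e_{ij}$ are its matrix units, then $s=\sum\pi(e_{ij})\iota'(e_{ji})$ is a self-adjoint unitary which interchanges $\pi(A_0)$ and $\iota'(A_0)$. Put
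$$
Q_r=\Ad e^{i\pi r(1-s)/2}(P)\qquad(0\leq r\leq1).
$$
Then $Q_0=P$, $Q_r-P\in I(X)$, and $Q_1=sPs$ commutes with $\pi(A_0)$.

Let $v$ be the transport of $R_r=R(Q_r)$. By \ref{toep} we have $v\in1+I(\tilde X)$, and $T$ and $A_0$ can be chosen so that
$$
\|\theta_t(v)-v\|<\eps\quad(|t|\leq1),\qquad\|[R_1,\tilde\pi(a)]\|<\eps\quad(a\in F).
$$
On $R_0\tilde X=M\oplus X^+$ consider the ucp maps
$$
\Psi(a)=R_0\tilde\pi(a)R_0=\psi(a)\oplus\tilde\pi(a)|X^+,\qquad\Phi(a)=R_0v^*\tilde\pi(a)vR_0.
$$
Then $\Phi-\Psi$ takes values in $I(M\oplus X^+)$. The map $\Phi$ is multiplicative on $F$ to within $\eps$, and equivariant on the unit ball for $|t|\leq1$ to within $2\eps$.

Apply \ref{trans} to a set containing all $\Phi(a)-\Psi(a)$ and all $\psi(a)\psi(b)-\psi(ab)$, and put
$$
\phi(a)=\psi(a)+\Theta(\Phi(a)-\Psi(a)).
$$
This is a unital self-adjoint linear map of norm at most $3$. Since $\Psi(a)\Psi(b)-\Psi(ab)=\psi(a)\psi(b)-\psi(ab)$ is fixed by $\Theta$, we have
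\begin{eqnarray*}
\phi(a)\phi(b)-\phi(ab)&=&\Theta(\Phi(a)\Phi(b)-\Phi(ab)),\\
\theta_t\phi(a)-\phi\alpha_t(a)&=&\Theta(\theta_t\Phi(a)-\Phi\alpha_t(a)).
\end{eqnarray*}
So $\phi$ satisfies the same estimates as $\Phi$. The diagonal argument, applied to the maps $\phi-\psi$, gives an exact solution.
\end{pf}

\begin{prop}\label{uniq}
Let $\iota$ be as in \ref{exist}. Let $\phi_0,\phi_1:A\to M\cap\iota(A)'$ be unital equivariant homomorphisms which agree modulo $J$. For any finite $F\subset A$ and $\eps>0$ there is a unitary $u\in M$ such that
$$
\|u\phi_0(a)u^*-\phi_1(a)\|<\eps\quad(a\in F),\qquad\|\theta_t(u)-u\|<\eps\quad(|t|\leq1).
$$
\end{prop}
\begin{pf}
Let $X=M\oplus M$ and $\pi=\phi_0\oplus\phi_1$. Choose $T$ and $A_0$ as in the preceding proof, and put $s_k=\sum\phi_k(e_{ij})\iota(e_{ji})$ for $k=0,1$. The unitary $w=s_1s_0$ lies in $1+J$, and $\Ad w\circ\phi_0=\phi_1$ on $A_0$.

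Let $P_r$ be the scalar projection onto the vector $(\cos\frac{\pi r}2,\sin\frac{\pi r}2)$, and let $Q_r=\Ad(1\oplus w)(P_r)$. Then $Q_0=P_0$, $Q_1=P_1$ and $Q_r-P_r\in I(X)$. Every $Q_r$ commutes with $\pi(A_0)$. By \ref{toep} we may therefore assume that the transport $v$ of $R(Q_r)$ satisfies $\|[v,\tilde\pi(a)]\|<\eps$ for $a\in F$ and $\|\theta_t(v)-v\|<\eps$ for $|t|\leq1$.

Modulo $I(\tilde X)$, the unitary $v$ equals the transport $v_0$ of $R(P_r)$. This is the rotation by $\pi/2$ on $X^{(0)}$ and the identity on the other $X^{(j)}$. Hence $v_0^*v$ restricts to a unitary $y\in1+I(M\oplus X^+)$ on $R(P_0)\tilde X=M\oplus X^+$. With $\Psi_k=\phi_k\oplus\tilde\pi|X^+$ we have
$$
\|y\Psi_0(a)y^*-\Psi_1(a)\|<\eps\quad(a\in F),\qquad\|\theta_t(y)-y\|<\eps\quad(|t|\leq1).
$$
Apply \ref{trans} to $\phi_0$ and a set containing $y-1$ and $(\phi_1-\phi_0)(A)$. The unitary $u=1+\Theta(y-1)$ satisfies $u\phi_0(a)u^*-\phi_1(a)=\Theta(y\Psi_0(a)y^*-\Psi_1(a))$, and so it is as required.
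\end{pf}

\section{Approximately inner flows}

We now combine the three preceding sections.

\begin{prop}\label{emb}
Let $\alpha$ be a flow on a UHF algebra $A$, and let $\beta$ be a flow on $B$, where $B$ is a UHF algebra or $\C$. Suppose that $K(\beta)\subset K(\alpha)$. Put $C=B\otimes A$ and $\rho=\beta\otimes\id$. Then, for suitable open sets $O_n$, there is a unital equivariant homomorphism
$$
\phi:(A,\alpha)\to M\subset E\cap B'.
$$
Modulo $J$ it agrees with a map $\psi:A\to E_0$ given by ucp maps of $A$ into tensor factors $L(W_n)$ of $U_n$.
\end{prop}
\begin{pf}
Let $(F_n)$ be an increasing sequence of finite sets with dense union in the unit ball of $A$. Take $(W_n,\psi_n,d_n,O_n)$ from \ref{model} for $F_n$ and $n$. Then $O_n\supset K(\rho)$ and $d=(d_n)$ is negligible. The $\psi_n$ define an equivariant ucp map $\psi:A\to E_0$. The positive element $\psi(a^*a)-\psi(a)^*\psi(a)$ has zero compression to $1-d$, so it lies in $J$. By polarization $\psi$ is a $J$-morphism. Apply \ref{exist}, with $\iota$ the embedding of $A$ as the second factor of $C$.
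\end{pf}

\begin{theo}\label{PS}
For a flow $\alpha$ on a UHF algebra $A$ the following conditions are equivalent:
\begin{enumerate}
\item $\alpha$ is approximately inner.
\item $\alpha$ is an MF flow.
\item $\alpha$ has a KMS state at every inverse temperature $c\in\R$.
\end{enumerate}
\end{theo}
\begin{pf}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are known; see \cite[Sections 1 and 2]{K2}.

(3)$\Rightarrow$(1). Since $K(\alpha)$ is closed, it is all of $\RR$. So \ref{emb} applies with $B=\C$, for any $q$. Fix a finite set $F\subset A$ and $\eps>0$. Choose a matrix subalgebra $A_0$ and a conditional expectation ${\cal E}$ onto it with $\|{\cal E}\alpha_t(a)-\alpha_t(a)\|<\eps$ for $a\in F$ and $|t|\leq1$. Lift $\phi|A_0$ to a sequence of unital homomorphisms with local ranges, and take a term far out. We get a matrix subalgebra $A_1$ of $A$, a graded space $V_q$ whose dimension is a power of $q$, and a unital homomorphism $\varphi:A_0\to A_1\otimes L(V_q)$ such that
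\begin{equation}\label{fin}
\|\Ad e^{itH}\varphi({\cal E}a)-\varphi({\cal E}\alpha_t(a))\|<3\eps\qquad(a\in F,\ |t|\leq1),
\end{equation}
where $H=1\otimes H_{V_q}$.

Do this for $q=2$ and $q=3$, with a common $A_1$. Every large integer $m$ is a non-negative integral combination of $\dim V_2$ and $\dim V_3$. By taking direct sums we obtain a unital homomorphism $\varphi:A_0\to A_1\otimes M_m$ and a self-adjoint $H\in A_1\otimes M_m$ satisfying (\ref{fin}). Choose $m$ so that $A_1\otimes M_m$ embeds unitally in $A$. Then $\varphi=\Ad u|A_0$ for a unitary $u\in A$. With $h=u^*Hu$ we get $\|\Ad e^{ith}(a)-\alpha_t(a)\|<5\eps$ for $a\in F$ and $|t|\leq1$.
\end{pf}

\section{The flip automorphism}

In this section $A$ is a UHF algebra with $A\otimes A\cong A$ and $\gamma$ is a universal UHF flow on $A$. We choose $q$ so that $A\otimes M_{q^\infty}\cong A$. For brevity we say that $\alpha$ has the {\em flip property} if the flip is $\alpha$-invariantly approximately inner.

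UHF flows have this property, and it passes to tensor products. It also passes to cocycle perturbations. Indeed, if $w$ is an $\alpha$-cocycle, then $w_t\otimes w_t$ is fixed by $\sigma$, and so it commutes asymptotically with any unitaries $u_n$ such that $\Ad u_n\to\sigma$.

\begin{prop}\label{abs}
Let $\alpha$ and $\beta$ be flows on $A$ such that $\alpha$ has the flip property and $\beta\otimes\gamma\cc\beta$. Then the following conditions are equivalent:
\begin{enumerate}
\item $K(\beta)\subset K(\alpha)$.
\item $\beta\otimes\alpha\ac\beta$.
\item $\beta\otimes\alpha\cc\beta$.
\end{enumerate}
\end{prop}
\begin{pf}
The implications (2)$\Rightarrow$(3)$\Rightarrow$(1) follow from the facts recalled in the introduction.

Assume (1), and write $B$ for the copy of $A$ on which $\beta$ acts. The flow $\gamma'=\bigotimes_n(\id_A\otimes\gamma^n)$ is a UHF flow on $\bigotimes_n(A\otimes U_n)\cong A$. Hence
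$$
\beta\otimes\gamma'\cc\beta\otimes\gamma\otimes\gamma'\cc\beta\otimes\gamma\cc\beta.
$$
Take $\phi$ from \ref{emb}, and place its $n$-th term in $B$ tensored with the $n$-th factor $A\otimes U_n$. This gives a unital equivariant homomorphism from $(A,\alpha)$ into the algebra of equicontinuous central sequences of $\beta\otimes\gamma'$. A cocycle perturbation changes neither this algebra nor its flow. So there is such a homomorphism, again denoted by $\phi$, for $(B,\beta)$.

The rest is the equivariant form of an argument of Effros and Rosenberg \cite{ER}. Let $u\in A\otimes A$ be an almost invariant unitary with $u^*(1\otimes a)u\approx a\otimes1$ for $a$ in a given finite set. The unitary $z=(\phi\otimes\id)(u)$ in the sequence algebra of $B\otimes A$ is almost invariant and commutes with $B\otimes1$. It satisfies $z^*(b\otimes a)z\approx b\phi(a)\otimes1$. Passing to representatives, we find unitaries $z_k\in B\otimes A$ such that
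$$
\|[z_k,b\otimes1]\|\to0,\quad\dist(z_k^*xz_k,B\otimes1)\to0,\quad\max_{|t|\leq1}\|(\beta_t\otimes\alpha_t)(z_k)-z_k\|\to0
$$
for all $b\in B$ and $x\in B\otimes A$. By \cite[Lemma 2.1]{Sz1}, these three conditions imply that $\beta$ is conjugate to the perturbation of $\beta\otimes\alpha$ by a cocycle which is a limit of coboundaries, uniformly on compact sets. This implies (2).
\end{pf}

\begin{prop}\label{generic}
Let $K\subset\RR$ be a closed set containing $0$, and let ${\cal F}_K$ be the set of flows $\alpha$ on $A$ with $K(\alpha)=K$. Then ${\cal F}_K$ is non-empty and completely metrizable, and the flows with the flip property form a dense $G_\delta$ subset of it.
\end{prop}
\begin{pf}
The set ${\cal F}_K$ is non-empty by the lemma below. The space of all flows on $A$ is complete for the metric $\sum_k2^{-k}\max_{|t|\leq1}\|\alpha_t(x_k)-\alpha'_t(x_k)\|$, where $(x_k)$ is dense in the unit ball. The condition $K(\alpha)\supset K$ is closed, and the condition $K(\alpha)\subset O$ is open when $O$ is open. So ${\cal F}_K$ is a $G_\delta$ subset of this space.

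For a finite set $F\subset A\otimes A$ and $\eps>0$, let ${\cal G}(F,\eps)$ be the set of $\alpha\in{\cal F}_K$ for which there is a unitary $u$ with
$$
\|uxu^*-\sigma(x)\|<\eps\quad(x\in F),\qquad\max_{|t|\leq1}\|(\alpha_t\otimes\alpha_t)(u)-u\|<\eps.
$$
This set is open. By Baire's theorem it suffices to show that it is dense.

Let $\alpha\in{\cal F}_K$, and take $\phi$ and $\psi$ from \ref{emb} with $(B,\beta)=(A\otimes A,\alpha\otimes\id)$. We have $C\otimes U_n\cong A$, so every unital embedding of a matrix subalgebra of $A$ into $C\otimes U_n$ extends to an isomorphism. Hence $\phi$ is represented by isomorphisms $\phi_n:A\to C\otimes U_n$. The flows $\alpha^n=\phi_n^{-1}(\rho\otimes\gamma^n)\phi_n$ belong to ${\cal F}_K$ and converge to $\alpha$. We claim that they lie in ${\cal G}(F,\eps)$ for large $n$.

Form the algebras of Section 4 for the flow $\rho\otimes\rho$ on $C\otimes C$, the subalgebra $\C1$ and the same sets $O_n$. Here we identify $U_n\otimes U_n$ with $U_n$ by relabelling the tensor factors. Call these algebras $M^{(2)}$ and $J^{(2)}$. If $d$ is negligible, so are $d\otimes1$ and $1\otimes d$. Hence $\Phi_0=(\phi_n\otimes\phi_n)_n$ is an equivariant homomorphism of $A\otimes A$ into $M^{(2)}$, and it agrees with $(\psi_n\otimes\psi_n)_n$ modulo $J^{(2)}$.

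The flip unitaries of $L(W_n)\otimes L(W_n)$ define an invariant self-adjoint unitary $s\in M^{(2)}$. The homomorphism $\Phi_1=\Ad s\circ\Phi_0\circ\sigma$ agrees with $\Phi_0$ modulo $J^{(2)}$. The ranges of $\Phi_0$ and $\Phi_1$ commute with $B\otimes B\subset M^{(2)}$, which contains a pointwise fixed unital copy of $A\otimes A$. So \ref{uniq} applies and gives a unitary $u$ with
$$
\|\Ad(su)\Phi_0(x)-\Phi_0\sigma(x)\|<\eps\quad(x\in F),\qquad\|\theta_t(su)-su\|<\eps\quad(|t|\leq1).
$$
Represent $su$ by unitaries and pull them back by $\phi_n\otimes\phi_n$. This proves the claim.
\end{pf}

Apart from the control at $\pm\infty$, the following lemma is contained in \cite{ET}. The construction used for that control follows \cite{BEH,MS,ET}.

\begin{lem}\label{range}
Every closed subset $K$ of $\RR$ containing $0$ equals $K(\alpha)$ for some flow $\alpha$ on $A$.
\end{lem}
\begin{pf}
The complement of $K$ is a countable union of intervals $(a,b)$ and $(a,\infty]$, with $0<a<b<\infty$, and of their negatives. We may take countable tensor products, and we may rescale or reverse time. So it is enough to realize $\RR\setminus(a,b)$ and $[-\infty,\log2]$. By \cite{ET}, every closed subset of $\R$ containing $0$ is $K(\alpha)\cap\R$ for a flow $\alpha$ on $A$. This settles the first case, because $K(\alpha)$ is closed.

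For the second case regard ${\bf D}=K_0(A)$ as a dense subring of $\R$. Order $G={\bf D}[x,x^{-1}]$ by strict positivity on $(0,2]$. This group is directed and unperforated. To check interpolation, suppose that $f_1,f_2<g_1,g_2$, labelled so that $f_1\leq f_2$ and $g_1\leq g_2$ near $0$. After subtracting $f_2$ and dividing by a power of $x$, we may assume that $f_2=0$ and that $g_1$ is a polynomial with $g_1(0)>0$. Then $\max(f_1,0)$ and $\min(g_1,g_2)$ extend continuously to $[0,2]$, and the first is strictly less than the second. So some element of ${\bf D}[x]$ lies strictly between them.

Thus $G=K_0(D)$ for a stable AF algebra $D$, and multiplication by $x$ is induced by an automorphism $\vartheta$. Tensoring with an automorphism of $A$ with the Rohlin property does not change $G$, so we may assume that $\vartheta$ has the Rohlin property. Every non-zero order ideal of $G$ contains a power of $x$, so $D$ has no non-trivial invariant ideals. Hence $D\rtimes_\vartheta\Z$ is simple, and its traces come from invariant traces of $D$. The latter correspond to the multiples of evaluation at $x=1$. By the Pimsner--Voiculescu sequence the crossed product has $K_0=G/(1-x)G={\bf D}$ and $K_1=0$.

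Let $e\in D$ be a projection of class $1$. Unital simple separable nuclear ${\cal Z}$-stable $C^*$-algebras satisfying the UCT are classified by $K$-theory and traces (see \cite{CGSTW}). Therefore $e(D\rtimes_\vartheta\Z)e\otimes A\cong A$. Let $u$ be the unitary implementing $\vartheta$. Let $\alpha$ be the flow induced on this algebra by fixing $D$ and $A$ and sending $u$ to $e^{-it}u$.

For real $c\leq\log2$, evaluation at $x=e^c$ gives a trace $\tau_c$ on $D$ with $\tau_c\vartheta=e^c\tau_c$ and $\tau_c(e)=1$. Composed with the canonical expectation, it yields a KMS state at $c$. So $[-\infty,\log2]\subset K(\alpha)$.

Conversely, let $m>2l$ be positive integers. Then $m-lx$ is positive in $G$, so there is an $m\times l$ matrix $y$ over $D$ with $y^*y=\vartheta(e)\otimes1_l$ and $yy^*\leq e\otimes1_m$. The elements $w_{ij}=y_{ij}u$ lie in the corner and satisfy
$$
\alpha_t(w_{ij})=e^{-it}w_{ij},\qquad\sum w_{ij}^*w_{ij}=le,\qquad\sum w_{ij}w_{ij}^*\leq me.
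$$
This excludes ground states, and a KMS state at $c\in\R$ forces $l\leq e^{-c}m$. Hence $K(\alpha)=[-\infty,\log2]$.
\end{pf}

\begin{theo}\label{main}
Let $A$ be a UHF algebra with $A\otimes A\cong A$, and let $\gamma$ be a universal UHF flow on it. There are flows $\gamma_K$ on $A$, indexed by the closed sets $K\subset[-\infty,\infty]$ containing $0$, such that
$$
K(\gamma_K)=K,\qquad\gamma_{\RR}=\gamma,\qquad\gamma_K\otimes\gamma_L\cc\gamma_{K\cap L},
$$
and such that, for every flow $\alpha$ on $A$ with $\alpha\otimes\gamma\cc\alpha$, the following conditions are equivalent:
\begin{enumerate}
\item $\alpha\ac\gamma_{K(\alpha)}$.
\item $\alpha\cc\gamma_{K(\alpha)}$.
\item $\sigma$ is $\alpha$-invariantly approximately inner.
\end{enumerate}
Moreover, whether or not these conditions hold, $\alpha\otimes\gamma_K\cc\alpha$ if and only if $K(\alpha)\subset K$.
\end{theo}
\begin{pf}
Put $\gamma_{\RR}=\gamma$. For $K\neq\RR$, take by \ref{generic} a flow in ${\cal F}_K$ with the flip property, and let $\gamma_K$ be its tensor product with $\gamma$, transferred to $A$. In all cases $\gamma_K$ has the flip property, absorbs $\gamma$, and satisfies $K(\gamma_K)=K$.

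The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) follow at once. If (3) holds and $K=K(\alpha)$, then \ref{abs} applies to the pair $\alpha,\gamma_K$ in both orders. It gives
$$
\alpha\ac\alpha\otimes\gamma_K\ac\gamma_K,
$$
which is (1). Applying this to $\alpha=\gamma_K\otimes\gamma_L$ gives the product formula. The last assertion is \ref{abs}.
\end{pf}

\begin{cor}\label{many}
There are continuum many cocycle conjugacy classes of flows on $A$ which absorb $\gamma$ and have the flip property. Exactly one of them, the class of $\gamma$, consists of approximately inner flows.
\end{cor}
\begin{pf}
By \ref{main} the classes correspond to the closed sets $K\ni0$. By \ref{PS} a flow is approximately inner exactly when its set is $\RR$.
\end{pf}

\begin{rem}
The hypothesis $\alpha\otimes\gamma\cc\alpha$ cannot be omitted from \ref{main}. The trivial flow has the flip property and $K(\id)=\RR$, but its cocycle perturbations are inner, while $\gamma$ is not. The points $\pm\infty$ cannot be omitted from the invariant either. For example, the four flows $\gamma_K$ with $\{0\}\subset K\subset\{-\infty,0,\infty\}$ are mutually not cocycle conjugate, although each of them has the trace as its only KMS state at a real inverse temperature.
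\end{rem}

\end{document}
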